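# Sparse regression without design conditions: a fourth-power computational barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

Best subset selection predicts well in any $k$-sparse Gaussian linear model with $p$ covariates from $O(k\log p)$ observations, however correlated the covariates are. For efficient estimators with unrestricted output, the best known evidence of hardness stops at $k^2$ observations. We pass this barrier.

We prove a low-degree lower bound at $k^{4-\varepsilon}(\log p)^C$ observations, for all fixed $\varepsilon,C>0$. Any polynomial-time estimator that succeeds at this sample size, even when given the covariance matrix, would solve an explicit planted problem that low-degree polynomials cannot solve. A second construction gives an unconditional statistical query lower bound with exponent $2\log_2 e=2.885\ldots$

## 1. Introduction

Huang, Horowitz and Wei [1] study sparse additive models $Y=\sum_j f_j(X_j)+\xi$ with a fixed number of nonzero components. They emphasize avoiding compatibility and irrepresentable conditions, and they ask what happens when the number of components grows. The underlying question is how many components an efficient method can handle when nothing is assumed about the dependence among covariates. It is open already for linear components, the case we study.

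**Model.** Under $\mathcal M(\Sigma,\beta)$ we observe independent copies of
$$x\sim N(0,\Sigma),\qquad Y=\langle x,\beta\rangle+\xi,\qquad \xi\sim N(0,1),$$
with $\xi$ independent of $x$. The vector $\beta\in\mathbb R^p$ has at most $k$ nonzero entries, and $\|\beta\|_\Sigma:=(\beta^\top\Sigma\beta)^{1/2}\le 2$. An estimator *succeeds* if it returns a function $\hat h$ with
$$\mathbb E_x\big(\hat h(x)-\langle x,\beta\rangle\big)^2\le 1/2 .$$
The function need not be sparse or linear. Thus spline-based additive estimators, and any selection rule followed by refitting, are covered. A polynomial-time estimator must return a function that can be evaluated in polynomial time.

### Previous results

Best subset selection succeeds with $O(k\log p)$ observations. No polynomial-time estimator is known to succeed in general with $o(p)$.

Strong hardness results are known when the output must be sparse [2, 3, 4] or the estimator belongs to a specific family [5]. For unrestricted output, the best results are due independently to Buhai, Ding and Tiegel [6] and to Kelner, Koehler, Meka and Rohatgi [7]. They reduce from negatively spiked sparse PCA, which they prove hard at $k^{2-\varepsilon}$ observations for low-degree polynomials and, in [6], for statistical query algorithms.

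Their instances are solvable with $O(k^2\log p)$ observations, so a stronger bound needs a different construction, as [6] notes. Chandrasekaran, Meka and Stavropoulos [8] record the quadratic bound as the state of the art. They also give an algorithm for uniformly random supports that uses about $k^4\log p$ observations, up to a doubly logarithmic dependence on the condition number.

### New results

**Theorem 1 (low-degree bound).** Fix $\varepsilon\in(0,1]$ and $C>0$. There are $\gamma'>0$, a sequence $(k,p,N)$ with $k\to\infty$ and $N\ge k^{4-\varepsilon}(\log p)^C$, and two distributions on samples of size $N$, as follows.

- Under the first, the sample comes from $\mathcal M(\Sigma,\beta)$ for a random pair $(\Sigma,\beta)$ with $\|\beta\|_\Sigma=1$.
- Under the second, the covariates are Gaussian with a random covariance, and the responses are independent of them.

Uniformly over polynomials $q$ in the sample of degree at most $(\log p)^{1+\gamma'}$,
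$$|\mathbb E_1q-\mathbb E_2q|=o\big(\sqrt{\operatorname{Var}_2 q}\big).$$

Section 3 defines a planted distribution $P^\eta$ and a standard Gaussian null $Q$, on data of size polynomial in $p$. We prove the same low-degree bound for this pair.

**Theorem 2 (reduction).** Suppose a polynomial-time estimator, given $k$, a positive definite $\Sigma$, and $n\le k^{4-\varepsilon}(\log p)^C$ observations, succeeds with probability at least $1/2$ in every model $\mathcal M(\Sigma,\beta)$. Then a polynomial-time test distinguishes $P^\eta$ from $Q$ with error probability $o(1)$.

A statistical query (SQ) algorithm accesses the distribution through the oracle $\mathrm{VSTAT}(n)$, which models $n$ observations [9]. Given a $[0,1]$-valued function of $(x,Y)$ with mean $\pi$, the oracle returns $\pi$ to within $\max\{1/n,\sqrt{\pi(1-\pi)/n}\}$.

**Theorem 3 (SQ bound).** There is a sequence $(k,p)$ with $k\to\infty$ and $\log p=O(\log^3k\,\log\log k)$ for which the following holds. Any SQ algorithm that succeeds with probability at least $1/2$ in every model needs $p^{\omega(1)}$ queries to $\mathrm{VSTAT}(n)$, where
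$$n=k^{2\log_2e-o(1)}=k^{2.885\ldots}.$$
If the algorithm is given $\Sigma$, the same holds with $n=k^{\log_2e-o(1)}$.

In Theorem 3, best subset selection needs only $k^{1+o(1)}$ observations.

**Scope.** Theorems 1 and 3 are unconditional. Theorem 2 rules out all polynomial-time estimators only under the conjecture that $P^\eta$ and $Q$ cannot be distinguished efficiently. This is the same kind of evidence as in [6, 7], but for a new planted problem. The conjecture is specific to that problem, since general forms of the low-degree conjecture are false [10, 11].

In our instances $k=p^{o(1)}$. The covariates are Gaussian, rather than compactly supported as in [1]. We do not prove a superpolynomial gap. The algorithm of [8] is not a matching upper bound, because our supports depend on the design.

### The idea

We take covariates $x_j=\langle z,\phi_j\rangle$ for a Gaussian vector $z$, and a unit vector $f$ that is a $k$-sparse combination of the $\phi_j$. As in [6, 7], we make the variance of $z$ along $f$ small and let the response reveal that direction. Heuristically, if an algorithm can only guess $f$ to correlation $\rho$, it then needs about $\rho^{-2}$ observations. Orthonormal $\phi_j$ give $\rho\approx1/k$, which is the quadratic barrier.

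Our $\phi_j$ are rank-one matrices, and $f$ is the small remainder left when $k$ of them nearly cancel. This remainder has rank of order $k$, which makes $\rho$ smaller than 1 by a factor $k$. Its singular vectors lie in dimension nearly $k\log p$, too large to search, which gives another factor $k$. Hence $\rho\approx k^{-2}$.

## 2. Gaussian preliminaries

Let $\psi_\alpha$ be the orthonormal Hermite polynomials, so that
$$e^{\langle s,w\rangle-\|s\|^2/2}=\sum_\alpha\psi_\alpha(w)\,s^\alpha/\sqrt{\alpha!}.$$
For a distribution $P$, write $\hat P(\alpha)=\mathbb E_P\psi_\alpha$ and
$$\mathcal A_D(P)=\sum_{|\alpha|\le D}\hat P(\alpha)^2 .$$
This is the usual low-degree quantity [12]. If $Q$ is standard Gaussian and $\deg q\le D$, Cauchy–Schwarz gives
$$|\mathbb E_Pq-\mathbb E_Qq|^2\le(\mathcal A_D(P)-1)\operatorname{Var}_Qq. \tag{1}$$

Replacing a coordinate $w_i$ by $\zeta w_i+\sqrt{1-\zeta^2}\,g_i$, with $g_i$ an independent standard Gaussian, multiplies $\hat P(\alpha)$ by $\zeta^{\alpha_i}$. We call this *$\zeta$-smoothing*.

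**Lemma 4.** If $P=N(\nu,I+B)$ and $\|B\|_{\rm op}<1$, then
$$\sum_\alpha\hat P(\alpha)^2=\det(I-B^2)^{-1/2}\exp\big(\nu^\top(I-B)^{-1}\nu\big).$$
If $\|B\|_{\rm op}\le1/2$, this is at most $\exp(\|B\|_F^2+2\|\nu\|^2)$. For any covariance $I+B$, and any $\zeta\in(0,1]$ with $\zeta^2\|B\|_{\rm op}\le1/2$,
$$\mathcal A_D(P)\le\zeta^{-2D}\exp\big(\zeta^4\|B\|_F^2+2\zeta^2\|\nu\|^2\big). \tag{2}$$

*Proof.* By Parseval, the sum is $\mathbb E_Q(dP/dQ)^2$. After diagonalizing $B$, each coordinate contributes the Gaussian integral $(1-b^2)^{-1/2}e^{\nu_i^2/(1-b)}$. The second claim uses $-\frac12\log(1-b^2)\le b^2$ for $|b|\le1/2$. For (2), apply the second claim to the $\zeta$-smoothed law $N(\zeta\nu,I+\zeta^2B)$. ∎

For a unit vector $f$ and $\delta\in(0,1]$, let $R_f$ be the law of $(z,y)$, where
$$y\sim N(0,1),\qquad z=\delta yf+(I-ff^\top)g$$
and $g$ is an independent standard Gaussian vector. Thus
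$$z\sim N\big(0,I-(1-\delta^2)ff^\top\big),\qquad y=\langle z,f\rangle/\delta. \tag{3}$$

**Lemma 5.** There are numbers $w_{j,l}\ge0$, depending only on $\delta$, such that for all unit vectors $f,\bar f$,
$$\sum_{|\alpha|=j}\hat R_f(\alpha,l)\,\hat R_{\bar f}(\alpha,l)=w_{j,l}\langle f,\bar f\rangle^j .$$
Here $\alpha$ indexes $z$ and $l$ indexes $y$. The series $G(r)=\sum_{j,l}w_{j,l}r^j$ satisfies $G(0)=1$ and
$$G(r)\le\exp(r^2+2r\delta^2)\qquad(0\le r\le1/16).$$

*Proof.* We have
$$\mathbb E\,e^{\langle s,z\rangle+ty-\|s\|^2/2-t^2/2}=e^{\delta t\langle s,f\rangle-(1-\delta^2)\langle s,f\rangle^2/2}=:\sum_{j,l}\kappa_{j,l}\langle s,f\rangle^jt^l .$$
Hence $\hat R_f(\alpha,l)=\kappa_{j,l}\,j!\sqrt{l!/\alpha!}\,f^\alpha$ for $|\alpha|=j$. The multinomial theorem gives the identity, with $w_{j,l}=\kappa_{j,l}^2\,j!\,l!$.

Next, $G(r)$ is the sum of squared Hermite coefficients after $\sqrt r$-smoothing of $z$. The smoothed law is $N(0,I+B)$. Here $B$ vanishes off the plane spanned by $f$ and the $y$-axis, and on that plane it equals
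$$\begin{pmatrix}-r(1-\delta^2)&\sqrt r\,\delta\\ \sqrt r\,\delta&0\end{pmatrix}.$$
So $\|B\|_F^2\le r^2+2r\delta^2\le1/4$, and Lemma 4 applies. ∎

Finally, let $[a]$ denote $a$ clipped to $[-3,3]$. For random variables $t$ and $\hat h$,
$$t\sim N(0,1+o(1)),\quad \|\hat h-t\|_{L^2}^2\le\tfrac12+o(1)\quad\Longrightarrow\quad \mathbb E\,[\hat h]\,t>\tfrac14. \tag{4}$$
Indeed, clipping is a contraction and $\|[t]-t\|_{L^2}<0.03$, so $\|[\hat h]-t\|_{L^2}<0.74$. Now apply Cauchy–Schwarz.

## 3. The planted problem

Given $\varepsilon$ and $C$, put $\gamma=\varepsilon/12$ and fix an integer $J>4C/\varepsilon$. Let the integer $c$ tend to infinity, and set
$$M=2^{c^2},\qquad d=\lfloor c^{3-2\gamma}\rfloor,\qquad D=\lfloor c^{2+\gamma}\rfloor,\qquad N=\lfloor c^{(4-6\gamma)J}\rfloor,$$
$$k=(3c)^J,\qquad p=(3cM)^J,\qquad \delta=N^{-1/4},\qquad \eta=1/p,\qquad \mu=4\sqrt{(\log c)/c}.$$
Implied constants may depend on $\varepsilon$, $C$ and $J$. Since $\log p=\Theta(c^2)$,
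$$k^{4-\varepsilon}(\log p)^C/N=O(c^{2C-\varepsilon J/2})=c^{-\Omega(1)}. \tag{5}$$

**Data.** There are $J$ *lists* and $N$ *rows*. Each list has $3c$ boxes, indexed by $(b,l)\in\{-1,0,1\}\times\{1,\dots,c\}$. Each box holds $M$ vectors in $\mathbb R^{2d}$. Each row is a pair $(z,y)\in(\mathbb R^{d\times d})^{\otimes J}\times\mathbb R$.

**Null distribution $Q$.** All entries are independent standard Gaussians.

**Planted distribution $P$.** For each list, independently:

1. Draw independent uniform $d\times c$ matrices $U,V$ with orthonormal columns.
2. Draw independent Haar orthogonal $c\times c$ matrices $O_{-1},O_0,O_1$. Condition on all entries of $O_b^\top O_{b'}$, for $b\ne b'$, having magnitude at most $\mu$. Each entry violates this with probability at most $2c^{-8}$, so the event has probability $1-o(1)$.
3. Choose one uniformly random position in each box.
4. Draw a standard Gaussian $2d\times c$ matrix $S$. At the chosen position of box $(b,l)$, plant column $l$ of
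$$\Big(S+b\begin{pmatrix}U\\V\end{pmatrix}\Big)O_b .$$
Fill all other positions with independent standard Gaussian vectors.

List $i$ defines the matrix $f_i=U_iV_i^\top/\sqrt c$, which has unit Frobenius norm. Put $f=f_1\otimes\cdots\otimes f_J$, and draw the rows independently from $R_f$.

Let $P^\eta$ be obtained from $P$ by $\sqrt{1-\eta^2}$-smoothing of every entry. The small noise is there to remove exact algebraic relations.

**Features.** Split each list vector as $w=(w',w'')\in\mathbb R^d\times\mathbb R^d$. For every choice of one vector $w_i$ from each list, form
$$\phi=(w_1'w_1''^\top)\otimes\cdots\otimes(w_J'w_J''^\top).$$
Let $\Phi$ be the matrix with these $p$ columns.

**Lemma 6.** Under $P$ there is a $k$-sparse $\beta$, with entries of size $c^{O(1)}$, such that $\Phi\beta=f/\delta$.

*Proof.* Fix a list, and let $S',S''$ be the upper and lower halves of $S$. Since $O_bO_b^\top=I$, the planted vectors $w_{b,l}$ satisfy
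$$T_b:=\sum_{l=1}^c w_{b,l}'w_{b,l}''^\top=(S'+bU)(S''+bV)^\top .$$
Therefore $T_1-2T_0+T_{-1}=2UV^\top$. This writes $f_i$ as a combination of $3c$ matrices $w'w''^\top$. Take the tensor product over the lists and divide by $\delta$. ∎

## 4. The low-degree bound

**Proposition 7.** $\mathcal A_D(P^\eta)\le\mathcal A_D(P)=1+o(1)$.

The inequality follows from smoothing. For the rest, let $\theta$ collect the choices in steps 1–3 for all lists. Let $P_\theta$ be the conditional law of the data. Under $P_\theta$, the lists and rows are independent and Gaussian.

**Lemma 8.** For large $c$ and every $\theta$, the joint law $P_{\theta,I}$ of any set $I$ of $u$ planted vectors from one list satisfies $\mathcal A_D(P_{\theta,I})\le M^{u/2}$.

*Proof.* The case $u=0$ is trivial. Otherwise the law is Gaussian with mean $\nu$ and covariance $\mathrm{Id}+B$, where $\|\nu\|^2\le2u$ and $B=\mathrm{Id}_{2d}\otimes A$. The $u\times u$ matrix $A$ has zero diagonal. Its other entries are inner products of distinct columns of the matrices $O_b$, so they have magnitude at most $\mu$. Hence
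$$\|B\|_{\rm op}\le u\mu,\qquad \|B\|_F^2\le2du^2\mu^2 .$$

If $u\le c^{3\gamma/2}$, then $u\mu=o(1)$. Using (2) with $\zeta=1$,
$$\log\mathcal A_D\le32\,u\,c^{2-\gamma/2}\log c+4u=o(uc^2).$$

If $c^{3\gamma/2}<u\le3c$, use (2) with $\zeta=c^{-2}$. Since $\|B\|_{\rm op}\le3c$ and $\|B\|_F^2\le18c^5$,
$$\log\mathcal A_D\le4D\log c+o(1)=o(uc^2).$$

As $\log M=c^2\log2$, the claim follows in both cases. ∎

**Lemma 9.** Let $f,\bar f$ be independent copies and $\rho=\langle f,\bar f\rangle$. For integers $1\le j\le D$,
$$\|\rho\|_{L^j}\le\sqrt{j/D}\,\Big(\frac{6D}{cd}\Big)^J .$$

*Proof.* The variable $\rho$ is a product of $J$ independent copies of $\rho_1=c^{-1}\langle UV^\top,\bar U\bar V^\top\rangle$.

Realize $U,V$ as the polar factors of independent standard Gaussian $d\times c$ matrices $\Gamma,\Gamma'$. The factor $(\Gamma^\top\Gamma)^{1/2}$ is independent of $U$, and by rotation invariance its mean is $\kappa I$ for a scalar $\kappa$. Gordon's inequality [13] states that $\mathbb E\,\sigma_{\min}(\Gamma)\ge\sqrt d-\sqrt c$. So $\kappa\ge\sqrt d/2$, and
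$$UV^\top=\kappa^{-2}\,\mathbb E[\Gamma\Gamma'^\top\mid U,V].$$
By Jensen's inequality,
$$\|\rho_1\|_{L^j}\le\frac4{cd}\big\|\langle\bar U^\top\Gamma,\bar V^\top\Gamma'\rangle\big\|_{L^j}=\frac4{cd}\|\langle g,g'\rangle\|_{L^j},$$
where $g,g'$ are independent standard Gaussians in $\mathbb R^{c^2}$.

The length of a standard Gaussian in $\mathbb R^s$ has $L^j$ norm at most $\sqrt{s+j-1}$, by the formula for its even moments. Conditioning on $g'$ therefore gives
$$\|\langle g,g'\rangle\|_{L^j}\le\sqrt{j(c^2+j)}\le\sqrt{2jD}.$$
Thus $\|\rho_1\|_{L^j}\le\sqrt{j/D}\cdot6D/(cd)$. Take the $J$th power and use $j\le D$. ∎

*Proof of Proposition 7.* For independent $\theta,\bar\theta$,
$$\mathcal A_D(P)=\mathbb E\sum_{|\alpha|\le D}\hat P_\theta(\alpha)\hat P_{\bar\theta}(\alpha).$$
Each coefficient factors over the lists and the rows.

*Lists.* Let $u_i$ be the number of boxes of list $i$ in which $\theta$ and $\bar\theta$ choose the same position. A product of list coefficients vanishes unless its multi-index is supported on these $u_i$ vectors. By Cauchy–Schwarz and Lemma 8, the absolute values of these products, over degrees at most $D$, sum to at most $M^{u_i/2}$.

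*Rows.* Sum over all row multi-indices of total $z$-degree $j$ and total $y$-degree $l$. By Lemma 5 the result is $W_{j,l}\,\rho^j$ with $W_{j,l}\ge0$. Moreover, $v_j:=\sum_lW_{j,l}$ is the coefficient of $r^j$ in $G(r)^N$.

The $u_i$ are independent $\mathrm{Binomial}(3c,1/M)$ variables, and they are independent of $\rho$. Consequently
$$\mathcal A_D(P)\le(1+M^{-1/2})^{3cJ}\sum_{j=0}^Dv_j\,\mathbb E|\rho|^j .$$
The first factor is $1+o(1)$, and $v_0=1$.

For $1\le j\le D$, take $r=\sqrt{j/N}$, which is at most $1/16$ for large $c$. Since $\delta^2=N^{-1/2}$, Lemma 5 gives
$$v_j\le r^{-j}G(r)^N\le r^{-j}e^{j+2\sqrt j}\le\big(e^3\sqrt{N/j}\big)^j .$$
Together with Lemma 9, this yields $v_j\mathbb E|\rho|^j\le a^j$, where
$$a=e^3\sqrt{N/D}\,\Big(\frac{6D}{cd}\Big)^J.$$
Now $D/(cd)=(1+o(1))c^{-(2-3\gamma)}$ and $\sqrt N\le c^{(2-3\gamma)J}$. So $a=O(D^{-1/2})$, and the sum is $1+o(1)$. ∎

*Proof of Theorem 1.* From each row $(z,y)$, form $x=\Phi^\top z$ and $Y=y+\xi$ with fresh $\xi\sim N(0,1)$.

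Under $P$, condition on $\theta$ and the lists. By (3) and Lemma 6, we obtain $N$ independent observations from $\mathcal M(\Sigma,\beta)$ with
$$\Sigma=\Phi^\top\big(I-(1-\delta^2)ff^\top\big)\Phi,\qquad\|\beta\|_\Sigma=1.$$
Under $Q$, given the lists, the covariates are $N(0,\Phi^\top\Phi)$ and the responses are independent of them.

Each covariate is a polynomial of degree $2J+1$ in the original data. Let $q$ be a polynomial in the regression sample of degree at most $D/(2J+1)$. Averaging it over the $\xi$'s gives a polynomial of degree at most $D$ in the original data. Averaging preserves both means and does not increase the null variance. So (1) and Proposition 7 apply.

Finally, $(\log p)^{1+\gamma/3}\le D/(2J+1)$ for large $c$, and (5) gives the required sample size. ∎

## 5. Proof of Theorem 2

As usual, we allow real arithmetic and Gaussian sampling.

**The test.** From the observed data, compute $\Phi$. Let $X$ be the $N\times p$ matrix with rows $(\Phi^\top z)^\top$, and let $\mathbf y\in\mathbb R^N$ collect the $y$'s. Put
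$$\Sigma=X^\top X/N+\eta^2I .$$
Generate regression observations from fresh standard Gaussians $g\in\mathbb R^N$, $g'\in\mathbb R^p$ and $\xi\in\mathbb R$ by
$$x=X^\top g/\sqrt N+\eta g',\qquad t=\langle g,\mathbf y\rangle/\sqrt N,\qquad Y=t+\xi .$$
Given the data, $x$ is exactly $N(0,\Sigma)$.

Run the estimator on $k$, $\Sigma$ and $n$ such observations to obtain $\hat h$. Estimate
$$T=\mathbb E_{g,g'}\,[\hat h(x)]\,t$$
by an average over $N$ fresh draws. Repeat the procedure $\lceil\log c\rceil$ times. Declare "planted" if some estimate exceeds $1/8$.

The test runs in time polynomial in $p$. Under either hypothesis, $\|\mathbf y\|^2/N=1+o(1)$ with high probability. Each estimate then has variance $O(1/N)$, so with high probability all estimates are accurate to within $1/16$.

**Planted case.** Let $\beta$ be the vector of Lemma 6. Before smoothing, $X\beta=\mathbf y$ exactly.

The vector $X\beta-\mathbf y$ depends only on the rows and the planted vectors, which have $c^{O(1)}$ entries in all. Its coordinates are polynomials of bounded degree in these entries, with coefficients of size $c^{O(1)}$. With high probability, all these entries and their smoothing variables have magnitude at most $c$. Hence, after smoothing,
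$$\|X\beta-\mathbf y\|\le\eta\,c^{O(1)}.$$
It follows that
$$\mathbb E_{g,g'}\big(t-\langle x,\beta\rangle\big)^2=\|X\beta-\mathbf y\|^2/N+\eta^2\|\beta\|^2\le\eta^2c^{O(1)} .$$
In particular, $\|\beta\|_\Sigma=1+o(1)$.

Two unit-variance Gaussians have total variation distance at most the difference of their means. So the simulated sample is within $n\eta\,c^{O(1)}=o(1)$ in total variation of a sample from $\mathcal M(\Sigma,\beta)$.

Given the data, the repetitions are independent, and each succeeds with probability at least $1/2-o(1)$. A success gives $T>1/4$ by (4). The test therefore declares "planted" with probability $1-o(1)$.

**Null case.** Here $\mathbf y$ is standard Gaussian and independent of $X$. Consider one repetition, and let $\Pi$ project onto the span of its $n$ vectors $g$.

Condition on $X$, on the randomness used to generate the training sample and run the estimator, and on $\Pi\mathbf y$. This determines $\hat h$, and hence the vector $v=\mathbb E_{g,g'}[\hat h(x)]\,g$, which has $\|v\|\le3$. The remainder $(I-\Pi)\mathbf y$ is still standard Gaussian on the orthogonal complement. Since $T=\langle v,\mathbf y\rangle/\sqrt N$,
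$$\mathbb E\,T^2\le\frac{9\,(\mathbb E\|\Pi\mathbf y\|^2+1)}N\le\frac{9(n+1)}N=c^{-\Omega(1)}$$
by (5). Markov's inequality and a union bound show that, with probability $1-o(1)$, every repetition has $|T|<1/16$. The test then declares "null". ∎

## 6. Proof of Theorem 3

An SQ algorithm has unlimited computation, so we now use a fixed public feature matrix. Let $m\to\infty$, and redefine
$$d=m^3,\qquad k=2^m,\qquad p=(2m+1)^d,\qquad\lambda=\exp(-m+m^{0.9})=k^{-\log_2e+o(1)} .$$
Let $\Phi$ have the columns $v^{\otimes m}$, for $v\in\{-m,\dots,m\}^d$.

**Proposition 10.** For large $m$ there is a set $\mathcal F$ of $p^{\omega(1)}$ unit vectors, each a combination of at most $k$ columns of $\Phi$, such that $|\langle f,\bar f\rangle|\le\lambda$ for distinct $f,\bar f\in\mathcal F$.

*Proof.* **Sparse vectors.** Let $s=(m!)^{-1/2}\sum_{\pi}e_{\pi(1)}\otimes\cdots\otimes e_{\pi(m)}$, the sum being over permutations. This is a unit vector, and $\langle s,K^{\otimes m}s\rangle=\operatorname{per}K$ for every $m\times m$ matrix $K$.

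For $H\in\{\pm1\}^{d\times m}$, put $T_H=H^{\otimes m}s$. The classical polarization identity gives
$$T_H=\frac1{2^m\sqrt{m!}}\sum_{\sigma\in\{\pm1\}^m}\Big(\prod_i\sigma_i\Big)(H\sigma)^{\otimes m}.$$
So $T_H$ uses at most $k$ columns of $\Phi$. Also $\langle T_H,T_{\bar H}\rangle=\operatorname{per}(H^\top\bar H)$.

**A permanent bound.** Suppose $\|K\|_{\rm op}\le1$ and $\|K\|_F\le m^{1/4}$. We claim that
$$|\operatorname{per}K|\le\exp\big(-m+O(m^{7/8})\big). \tag{6}$$
Write the singular value decomposition as $K=L\Lambda R^\top$. Cauchy–Schwarz gives the Marcus–Newman inequality
$$|\operatorname{per}K|^2\le\operatorname{per}(L\Lambda L^\top)\operatorname{per}(R\Lambda R^\top).$$
Each matrix $A$ on the right satisfies $0\preceq A\preceq I$ and $\operatorname{tr}A\le m^{3/4}$.

By Wick's formula, $\operatorname{per}A=\mathbb E\prod_i|w_i|^2$, where $w$ is a circular complex Gaussian with covariance $A$. For $\vartheta\in(0,1)$, the inequality $a\le e^{\vartheta a}/(e\vartheta)$ gives
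$$\operatorname{per}A\le(e\vartheta)^{-m}\det(I-\vartheta A)^{-1}\le(e\vartheta)^{-m}\exp\frac{\operatorname{tr}A}{1-\vartheta}.$$
Taking $\vartheta=1-m^{-1/8}$ proves (6).

**Packing.** Call $H$ *good* if $\|H^\top H/d-I\|_{\rm op}\le\epsilon_m:=\sqrt{2/m}$. For uniform $H$ we have $\mathbb E\|H^\top H/d-I\|_F^2<1/m$, so at least half of all sign matrices are good.

Fix a good $H$. For a uniform sign vector $h\in\mathbb R^d$ and a standard Gaussian $g\in\mathbb R^m$,
$$\mathbb E\,e^{\|H^\top h\|^2/(8d)}=\mathbb E\,e^{\langle Hg,h\rangle/(2\sqrt d)}\le\mathbb E\,e^{\|Hg\|^2/(8d)}\le\mathbb E\,e^{\|g\|^2/4}=2^{m/2}.$$
Hence a uniform $\bar H$ satisfies
$$\Pr\big(\|H^\top\bar H/d\|_F>m^{1/4}\big)\le2^{m^2/2}e^{-d\sqrt m/8}\le e^{-d\sqrt m/9}.$$
Greedy selection now gives at least $\frac12e^{d\sqrt m/9}=p^{\omega(1)}$ good matrices with $\|H^\top\bar H/d\|_F\le m^{1/4}$ for every distinct pair.

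For such a pair, (6) applies to $K=H^\top\bar H/(d(1+\epsilon_m))$. Also $\|T_H\|^2\ge(d(1-\epsilon_m))^m$. So the normalized vectors $T_H/\|T_H\|$ have inner products of magnitude at most
$$\Big(\frac{1+\epsilon_m}{1-\epsilon_m}\Big)^m e^{-m+O(m^{7/8})}\le\lambda .\qquad∎$$

We finish with the correlation argument of [9].

**The models.** For $f\in\mathcal F$, draw $(z,y)\sim R_f$ and observe $x=\Phi^\top z$ and $Y=y+\xi$. By (3) and Proposition 10, this is a model $\mathcal M(\Sigma,\beta)$ with $\|\beta\|_\Sigma=1$.

- For the first assertion of Theorem 3, take $\delta^2=\lambda$ and $n=1/(16\lambda^2)$.
- For the second, take $\delta=1$ and $n=1/(16\lambda)$. Then $\Sigma=\Phi^\top\Phi$ for every $f$, so revealing $\Sigma$ gives no information.

**Correlations.** Let $\mathbb E_0$ refer to independent $z\sim N(0,I)$ and $Y\sim N(0,2)$. Let $L_f$ be the density of $(z,Y)$ in model $f$ with respect to this law.

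The variable $Y/\sqrt2$ is a $2^{-1/2}$-smoothing of $y$. So Lemma 5 gives, for distinct $f,\bar f\in\mathcal F$,
$$|\mathbb E_0(L_f-1)(L_{\bar f}-1)|\le G(\lambda)-1\le\frac1{4n}.$$
The covariance $I+B$ of $(z,Y/\sqrt2)$ has $\det(I+B)=\delta^2/2$ and $\det(I-B)=2-3\delta^2/2\ge1/2$, and both matrices are positive definite. So Lemma 4 gives $\mathbb E_0L_f^2\le2/\delta$.

**Few models are affected by one query.** For a square-integrable function $q$, call $f$ *exceptional* if
$$|\mathbb E_fq-\mathbb E_0q|^2>\operatorname{Var}_0(q)/(2n).$$
Suppose $r$ vectors are exceptional. Sum the functions $L_f-1$ over them, with the signs of their deviations, and apply Cauchy–Schwarz. This gives
$$\frac{r^2}{2n}\le\frac{2r}\delta+\frac{r^2}{4n},\qquad\text{so}\qquad r\le\frac{8n}\delta .$$

Now let $q$ take values in $[0,1]$, and let $f$ be non-exceptional. Put $\pi=\mathbb E_fq$ and $\Delta=|\pi-\mathbb E_0q|$. Since $\operatorname{Var}_0q\le\pi(1-\pi)+\Delta$, we get
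$$\Delta\le\max\{1/n,\sqrt{\pi(1-\pi)/n}\}.$$
Thus $\mathbb E_0q$ is a valid oracle answer.

**Conclusion.** Use the oracle that answers $\mathbb E_0q$ whenever this is valid. Fix the coins of an algorithm making at most $\ell$ queries. Consider its run when every answer is $\mathbb E_0q$, and let $\hat h$ be the output of that run.

The function $[\hat h(x)]\,Y$ has null mean $0$ and null variance at most $18$. By (4), its mean exceeds $1/4$ in every model where $\hat h$ succeeds. Every such $f$ is therefore exceptional for this function.

Hence the algorithm can succeed only if $f$ is exceptional for one of $\ell+1$ fixed functions. For uniform $f\in\mathcal F$, its success probability is at most
$$\frac{8n(\ell+1)}{\delta\,|\mathcal F|}.$$
Since $n/\delta=k^{O(1)}$, success probability $1/2$ forces $\ell=p^{\omega(1)}$. ∎
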